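\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}\newcommand{\G}{\mathcal G}\newcommand{\Hs}{\mathcal H}
\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}\newcommand{\Z}{\mathcal Z}
\newcommand{\W}{\mathcal W}\newcommand{\Ex}{\mathbb E}\newcommand{\ep}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}\DeclareMathOperator{\var}{var}

\title{The Perturbation Problem for $\Z$-stable $\mathrm C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is a universal $\gamma>0$ such that every C$^*$-algebra within Kadison--Kastler distance $\gamma$ of a separable $\Z$-stable C$^*$-algebra is $\Z$-stable. Neither algebra is assumed to be nuclear, simple or unital. This answers Problem XCIX of Schafhauser, Tikuisis and White.
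\end{abstract}

\maketitle

\section{Introduction}

For C$^*$-algebras $\A,\B\subset\B(\Hs)$, let $d(\A,\B)$ be the Hausdorff distance between their unit balls. R.~Kadison and D.~Kastler introduced this metric in \cite{KK} and conjectured that sufficiently close algebras are unitarily conjugate. The conjecture has recently been proved for von Neumann algebras \cite{OA1} and disproved for separable C$^*$-algebras \cite{OA2}, so for the latter one has to ask which properties survive a small perturbation. Call $\A$ \emph{$\Z$-stable} if $\A\cong\A\otimes\Z$, where $\Z$ is the Jiang--Su algebra \cite{JS}. The last of the 99 problems of C.~Schafhauser, A.~Tikuisis and S.~White \cite[Problem XCIX]{STW} asks whether $\Z$-stability passes to nearby algebras. The closest earlier results are the following.
\begin{itemize}
\item[(i)] If $\A$ is separable and nuclear, every sufficiently close $\B$ is isomorphic to $\A$ \cite{CSSWW}.
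\item[(ii)] If $\A$ is $\Z$-stable, every sufficiently close $\B$ has the same Cuntz semigroup \cite{PTWW}.
\item[(iii)] Being simple and purely infinite passes to nearby algebras \cite{CSSW}.
\item[(iv)] The McDuff property passes to nearby $\mathrm{II}_1$ factors \cite{CCSSWW}.
\end{itemize}
Outside the nuclear case, regularity of the Cuntz semigroup does not force $\Z$-stability, so (ii) does not decide the problem.

In this paper we answer it affirmatively for all separable C$^*$-algebras (Corollary \ref{main}). What we prove directly is that the central sequence algebra of $\B$ has no characters (Theorem \ref{nochar}). The passage from there to $\Z$-stability is the criterion proposed by E.~Kirchberg and M.~R{\o}rdam \cite{KR} and established in the preprint \cite{OA3}. This is the only recent preprint on which we rely.

Our first step rests on the idea of M.~Johanesov\'a and W.~Winter \cite{JW} that a matrix coordinate of any size can be moved into a commuting copy of $\Z$, at a cost independent of its size. Through \cite{PTWW}, it implies that central sequences of $\A$ commute with columns over $\B$ of any length, up to a small fixed error. Our last step resembles it: our central sequences for $\B$ are obtained by moving the coordinate of a very long column into an almost central subalgebra, which takes the place of the tensor factor that $\B$ is not yet known to have.

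In between, the fixed error must be made to tend to zero without the help of amenability. The main new tool is Theorem \ref{lift}. A sequence of nearly central elements can be perturbed so that any $r$ prescribed partial sums have commutators of size $O(\log r)$, however many terms they contain. This rests on an entropy inequality, Proposition \ref{entropy}. Its proof borrows the interpolation method for recovery maps \cite{JRSWW,FHSW} and the transfer functions of operator model theory; the feedback loop in it was suggested by \cite{BY}. We also use two classical devices, random variables with limited independence \cite{ABI} and the Jordan--Wigner transformation.

\section{Notation and Preliminaries}

We write $|x|^2=x^*x$, $x^u=u^*xu$ and $c(U,V)=UVU^*V^*$. Put $d_{\rm cb}(\A,\B)=\sup_nd(M_n(\A),M_n(\B))$. The following quantitative form of the result of \cite{JW} is contained in \cite[Section 4]{PTWW}.

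\begin{theorem}\label{cb}
There is a universal $C$ such that $d_{\rm cb}(\A,\B)\le C\,d(\A,\B)$ whenever $\A$ is $\Z$-stable.
\end{theorem}

Fix a free ultrafilter $\omega$ on $\mathbb N$. We regard the norm ultrapowers $\A_\omega$ and $\B_\omega$ as subalgebras of $\B(\Hs)_\omega$ and put $\tilde\B_\omega=\B_\omega+\mathbb C1$. Every separable subalgebra of $\B_\omega$ has a \emph{local unit}, that is, a positive contraction in $\B_\omega$ acting on it as the identity. For separable $\B$, Kirchberg's central sequence algebra is
\[
F_\omega(\B)=(\tilde\B_\omega\cap\B')/\{x\in\tilde\B_\omega\cap\B':x\B=0\}.
\]

\begin{theorem}[\cite{OA3}]\label{crit}
Let $\B\ne0$ be separable and unital, and let $\omega$ be any free ultrafilter. Then $\B$ is $\Z$-stable if and only if $F_\omega(\B)$ has no characters.
\end{theorem}

The `if' part extends to non-unital $\B$. Indeed, choose a separable unital $\D\subset F_\omega(\B)$ without characters \cite[Section 3]{KR}. The infinite maximal tensor power of $\D$ is $\Z$-stable by Theorem \ref{crit}, and it maps unitally to $F_\omega(\B)$ by \cite[Section 1]{Ki}. So $\Z$ embeds unitally in $F_\omega(\B)$, and $\B$ is $\Z$-stable by \cite[Section 4]{Ki}.

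For a unital inclusion $\N\subset\M$ and $z\in\M$, let
\[
\delta(z,\N)=\sup\big\{\|([z,a_i])_i\|:(a_i)_i\text{ a finite column over $\N$ of norm at most }1\big\}.
\]
If $a_i\in\N$ and $\sum a_i^*a_i=1$, then $\|\sum a_i^*za_i-z\|\le\delta(z,\N)$.

Let $g=(g_1,\dots,g_r)$ be positive functionals on $\M$ with sum $\Phi$. For a unital subalgebra $\D\subset\M$ put
\[
I_g(\D)=\sum_iS(g_i|_\D\,\|\,\Phi|_\D),
\]
where $S$ is Araki's relative entropy, with the convention $S(\varphi\|\psi)=\varphi(\log\varphi-\log\psi)$ for matrices. By \cite[Chapter 5]{OP}, $I_g(\D)$ is increasing in $\D$, and it is sublinear and weak$^*$ lower semicontinuous in $g$. It can be computed in any representation in which $\Phi$ is normal. If $\Phi$ is a state, then $-\log r\le I_g(\D)\le0$.

\begin{proposition}\label{entropy}
Let $\N\subset\M$ be a unital inclusion of separable $\mathrm C^*$-algebras, let $g$ be as above, and let $b_1,\dots,b_r\in\N$ be unitaries. Define $\psi(x)=\sum_ig_i(b_i^*xb_i-x)$ for $x\in\M$. If $z\in\M$ is a self-adjoint contraction with $\delta(z,\N)\le\ep\le1/100$, then
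\[
\psi(z)\le I_g(\M)-I_g(\N)+10\ep\|\psi\|.
\]
\end{proposition}

\begin{proof}
Pass to weak closures in the GNS representation of $\Phi$. By Kaplansky's theorem this preserves $\|\psi\|$ and the bound on $\delta(z,\N)$. Add $t(\Phi+\varphi)$ to each $g_i$, where $\varphi$ is a faithful normal state. Sublinearity and lower semicontinuity show that both entropies converge as $t\to0$. So we may assume that $\Phi$ is faithful and that each $g_i$ dominates a positive multiple of $\Phi$.

For $\D=\N,\M$, let $a_i^\D(\zeta)=(g_i|_\D)^\zeta(\Phi|_\D)^{-\zeta}\in\D$ be the continuation of the Connes cocycle \cite[Section VIII.3]{Ta}. It is bounded and strongly continuous for $|\mathrm{Re}\,\zeta|\le\frac12$, analytic in the interior, and unitary for $\mathrm{Re}\,\zeta=0$. Moreover
\[
\sum_i|a_i^\D(\tfrac12+it)|^2=1\quad(t\in\mathbb R),\qquad\sum_ig_i\big((a_i^\D)'(0)\big)=I_g(\D).
\]
Work in the Haagerup space $L=L^2(\M)$ and put $\xi=\Phi^{1/2}$. For $0\le\mathrm{Re}\,\zeta\le\frac12$ define $A(\zeta)\colon L\to L^{\oplus r}$ by
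\[
A(\zeta)h=\big(b_i\,a_i^\N(\zeta)\,h\,r_i(\zeta)\big)_i,\qquad r_i(\zeta)=\Phi^{\zeta-1/2}g_i^{1/2-\zeta}=a_i^\M(\tfrac12-\bar\zeta)^*.
\]
On the left boundary line $\sum r_ir_i^*=1$, and on the right one each $r_i$ is unitary. Hence $A(\zeta)$ is isometric on both lines and contractive between them. Also $A(\zeta)\xi=(b_ia_i^\N(\zeta)a_i^\M(\zeta)^{-1}g_i^{1/2})_i$. This is differentiable at $0$, and its derivative $\dot v$ satisfies
\begin{equation}\label{der}
\langle\dot v,A(0)\xi\rangle=I_g(\N)-I_g(\M).
\end{equation}

Let $\psi=\psi_+-\psi_-$ be the Jordan decomposition. The vectors $(A(0)\xi,\psi_-^{1/2})$ and $(\xi,\psi_+^{1/2})$ induce the same functional on $\M$. So there is a partial isometry $Q_0\colon L^{\oplus r}\oplus L\to L\oplus L$ which commutes with the left action of $\M$ and maps the first to the second. Fix $0<\kappa<1$, put $K=L\oplus L$, and define a left $\M$-linear contraction $Q\colon L^{\oplus r}\oplus K\to L\oplus K$ by
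\[
Q(v,k_1,k_2)=\big((1-\kappa)h+\sqrt\kappa\,k_2,\ k,\ \sqrt\kappa\,h\big),\quad\text{where }(h,k)=Q_0(v,k_1).
\]
Its corner $Q_{11}\colon L^{\oplus r}\to L$ has norm at most $1-\kappa$. The vectors $\xi_\pm=(\psi_\pm^{1/2},\sqrt\kappa\,\xi)\in K$ satisfy
\[
Q(A(0)\xi,\xi_-)=(\xi,\xi_+),\qquad\|\xi_\pm\|^2=\mu:=\tfrac12\|\psi\|+\kappa\Phi(1).
\]
For $k\in K$, the equation
\begin{equation}\label{loop}
(h,T(\zeta)k)=Q(A(\zeta)h,k)
\end{equation}
has the unique solution $h=(1-Q_{11}A(\zeta))^{-1}Q_{12}k$. This defines a bounded, strongly continuous family $T(\zeta)$, analytic in the open strip, with $T(0)\xi_-=\xi_+$.

Suppose that $w\in\M_+$ and that $A(\zeta)$ is contractive for the seminorm $\|w^{1/2}\cdot\|$. Since $Q$ commutes with $w$, \eqref{loop} shows that $T(\zeta)$ is contractive for this seminorm too. In particular $\|T(\zeta)\|\le1$. For $\mathrm{Re}\,\zeta=\frac12$ we may take for $w$ any positive fixed point of the normal unital map
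\[
x\mapsto\sum_ia_i^\N(\zeta)^*b_i^*\,x\,b_ia_i^\N(\zeta).
\]
Take a weak$^*$ cluster point of the Ces\`aro means of the orbit of $e^z$. Then $\|w-e^z\|\le\delta(e^z,\N)\le e\ep$, so $(1-e^2\ep)e^z\le w\le(1+e^2\ep)e^z$. Therefore
\[
\|e^{z/2}T(\zeta)e^{-z/2}\|^2\le\frac{1+e^2\ep}{1-e^2\ep}\le e^{20\ep}\qquad(\mathrm{Re}\,\zeta=\tfrac12).
\]
By the three lines theorem, $G(\zeta)=\langle e^{\zeta z}T(\zeta)e^{-\zeta z}\xi_-,\xi_+\rangle$ satisfies
\begin{equation}\label{three}
G(0)=\mu,\qquad|G(\theta)|\le\mu e^{20\ep\theta}\quad(0\le\theta\le\tfrac12).
\end{equation}

It remains to differentiate. Let $h(\theta)$ solve \eqref{loop} for $k=\xi_-$. Since
\[
(1-Q_{11}A(\theta))(h(\theta)-\xi)=Q_{11}(A(\theta)-A(0))\xi,
\]
both $h(\theta)$ and $T(\theta)\xi_-$ have right derivatives at $0$, say $\dot h$ and $\dot k$, and $(\dot h,\dot k)=Q(\dot v+A(0)\dot h,0)$. The contractions $Q$ and $T(0)$ preserve the norms of $(A(0)\xi,\xi_-)$ and $\xi_-$ respectively, so $Q^*(\xi,\xi_+)=(A(0)\xi,\xi_-)$ and $T(0)^*\xi_+=\xi_-$. Pairing with $(\xi,\xi_+)$ gives $\langle\dot k,\xi_+\rangle=\langle\dot v,A(0)\xi\rangle$. Thus, by \eqref{der},
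\[
G'(0+)=\langle z\xi_+,\xi_+\rangle-\langle z\xi_-,\xi_-\rangle+\langle\dot k,\xi_+\rangle=\psi(z)+I_g(\N)-I_g(\M).
\]
By \eqref{three} this is at most $20\ep\mu$. Now let $\kappa\to0$.
\end{proof}

A random variable \emph{uses $s$ bits} if it is a function on $\{0,1\}^s$ with the uniform measure. For $n\le2^s$, one obtains $n$ copies of it, any $p$ of which are independent, from $ps$ bits: evaluate a random polynomial of degree less than $p$ over $\mathbb F_{2^s}$ at $n$ points. For a unitary $y$ and a random unitary $u$ with an independent copy $u'$, put
\[
\var_u(y):=1-|\Ex y^u|^2=\Ex|y^u-\Ex y^u|^2=\tfrac12\Ex|y^u-y^{u'}|^2.
\]
Then $0\le\var_u(y)\le1$ and $\var_u(y)\le\Ex(|y-1|^2)^u$.

\begin{lemma}\label{moment}
{\rm(i)} Let $D_1,\dots,D_n$ be pairwise independent random positive contractions, and let $T=\sum\Ex D_j$. Then $\Ex(1+\sum D_j)^{-1}\le2(2+T)^{-1}$.

{\rm(ii)} Let $(y_j,y_j')$, $j\le n$, be pairwise independent random pairs of unitaries, such that values with different indices $j$ commute within $\eta$. Let $Y=\tilde y_n\cdots\tilde y_1$, where $\tilde y_j$ is $y_j$ or $y_j'$ according to independent fair coins. Suppose that $\frac14\sum\Ex|y_j-y_j'|^2\ge\beta w-\alpha$, where $0\le w\le1$ and $\alpha,\beta\ge0$. Then
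\[
1-|\Ex Y|^2\ \ge\ 1-\Ex|\Ex_{\rm coins}Y|^2\ \ge\ \frac\beta{2+\beta}\,w-\alpha-O(n^2\eta).
\]
\end{lemma}

\begin{proof}
(i) Put $S=\sum D_j$ and $a=(2+T)^{-1}$. Pairwise independence gives $\Ex S^2\le T+T^2$. Expanding $|S^{1/2}(1+S)^{-1/2}(1-(1+S)a)|^2\ge0$ gives $S(1+S)^{-1}\ge Sa+aS-a(S+S^2)a$. Hence $\Ex\,S(1+S)^{-1}\ge Ta$.

(ii) The first inequality is convexity. Put $p_j=(y_j+y_j')/2$, $q_j=(y_j-y_j')/2$ and $D_j=|q_j|^2=1-|p_j|^2$. For $R=(1+\sum_{i>j}D_i)^{-1}$ we have, up to errors $O(n\eta)$,
\[
p_j^*Rp_j\approx R-q_j^*Rq_j\le R-q_j^*R^2q_j\approx R-RD_jR\le(R^{-1}+D_j)^{-1}.
\]
By downward induction, $|\Ex_{\rm coins}Y|^2=|p_n\cdots p_1|^2\le(1+\sum D_j)^{-1}+O(n^2\eta)$. Now use (i), together with the operator monotonicity and concavity of $t/(2+t)$.
\end{proof}

A \emph{cone pair} $(p,x)$ consists of a positive contraction $p$ and an element $x$ with $px=x$ and $xp=0$. Then $x^2=0$, $[p,x]=x$, and the unitary $e^{i\pi p}$ anticommutes with $x$ and $x^*$.

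\begin{lemma}\label{cone}
For $\alpha>0$ there are $R,C$ with the following property. For all unitaries $U,V$ there are cone pairs $(p_i,x_i)_{i\le R}$ in $\mathrm C^*(U,V)$ with $\|x_i\|\le C$ and $\sum|x_i|^2\ge|c(U,V)-1|^2-\alpha$, such that
\[
\|[p_i,b]\|+\|[x_i,b]\|\le C\big(\|[U,b]\|+\|[V,b]\|\big)\quad\text{for all }b.
\]
\end{lemma}

\begin{proof}
The closed left ideal of $\mathrm C^*(\mathbb F_2)$ generated by the elements of square zero is invariant under unitary conjugation, hence two-sided. Square zero elements lift, so the quotient has none and is commutative. Thus $c(U,V)-1$ lies in this ideal, and after rescaling we find square zero elements with $\sum|x_i|^2\ge|c(U,V)-1|^2-\alpha/2$.

An element $x$ of square zero is a limit of elements $\phi(a)x\phi(-a)$ with $a=xx^*-x^*x$ and $\phi\in C_c^\infty(0,\infty)$. Replace $a$ and $x$ here by nearby $^*$-polynomials, keeping $a$ self-adjoint. Put $p=\phi_1(a)$, where $\phi_1\in C_c^\infty(0,\infty)$ takes values in $[0,1]$ and equals $1$ on the support of $\phi$. The commutator estimate follows by Fourier inversion.
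\end{proof}

When a product of almost commuting positive elements occurs in an inequality, we mean its real part. The usual telescoping inequalities for commuting products persist approximately, because $\|[a^{1/2},b]\|\le2\|[a,b]\|^{1/2}$ for $a\ge0$ and $\|b\|\le1$.

\section{The Main Results}

Let $\E_0\subset\E_1\subset\dots\subset\E_n$ be separable C$^*$-algebras with a common unit, and let $\Sigma$ be a finite set of \emph{sites}. Suppose that each site $k$ has a \emph{cell} $J(k)\in\{1,\dots,n\}$, algebras
\[
\E_{J(k)-1}\subset\N_k\subset\M_k\subset\E_{J(k)},
\]
and a self-adjoint contraction $z_k\in\M_k$ with $\delta(z_k,\N_k)\le\ep\le1/100$. Suppose also that $\Sigma$ is ordered compatibly with the cells and is divided into $q$ classes, so that $\M_k\subset\N_{k'}$ whenever $k<k'$ lie in the same class.

\begin{theorem}\label{lift}
For $\iota=1,\dots,r$ let $0\le J_\iota<n$, and let $\Sigma_\iota$ be a set of sites with $J(k)>J_\iota$. Let $b_\iota(x)\in\E_{J_\iota}$ be a contraction depending continuously on those variables $x_k=x_k^*\in\M_k$, $\|x_k-z_k\|\le10\ep$, for which $J(k)\le J_\iota$. Then the $x_k$, $k\in\Sigma$, can be chosen in these sets so that
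\[
\Big\|\Big[\sum_{k\in\Sigma_\iota}x_k,\ b_\iota(x)\Big]\Big\|\le2q\log(4r)+2\qquad(\iota=1,\dots,r).
\]
\end{theorem}

\begin{proof}
A contraction has the form $\frac12(u+u^*)+\frac i2(v+v^*)$, with unitaries $u,v$ depending continuously on it. So, on replacing $r$ by $4r$, we may assume that the $b_\iota$ are unitary and that the list contains $(\Sigma_\iota,b_\iota^*)$ along with $(\Sigma_\iota,b_\iota)$. It then suffices to arrange
\[
H_\iota(x):=\sum_{k\in\Sigma_\iota}(b_\iota^*x_kb_\iota-x_k)\le C:=q\log r+1\quad\text{for all }\iota.
\]

Let $\Omega$ be the weak$^*$ compact convex set of $r$-tuples $g$ of positive functionals on $\E_n$ whose sum is a state. Number the sites $1,\dots,|\Sigma|$. For each class meeting $\{1,\dots,k\}$ take its last site $k'\le k$, and let $P_k(g)$ be the sum of the resulting numbers $I_g(\M_{k'})+\log r$. Then $P_k$ is lower semicontinuous, $P_0=0$, $P_k\le q\log r$, and
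\[
P_k(g)-P_{k-1}(g)\ge I_g(\M_k)-I_g(\N_k).
\]

We construct norm continuous maps $g\mapsto x_k(g)$ inductively so that
\begin{equation}\label{sel}
\sum_{j\le k}\psi_j^g(x_j(g))<P_k(g)+\frac k{|\Sigma|},\qquad\psi_j^g(y):=\sum_{\iota:\,j\in\Sigma_\iota}g_\iota\big(y^{b_\iota(x(g))}-y\big).
\end{equation}
Note that $\psi_k^g$ involves only maps already constructed. Apply Proposition \ref{entropy} to $\N_k\subset\M_k$, with the unitary $b_\iota(x(g))\in\N_k$ if $k\in\Sigma_\iota$ and with $1$ otherwise. It gives
\[
\inf_y\psi_k^g(y)=\psi_k^g(z_k)-10\ep\|\psi_k^g|_{\M_k}\|\le P_k(g)-P_{k-1}(g),
\]
where $y$ ranges over the admissible values of $x_k$. So for each $g$ some value $y$ satisfies \eqref{sel}. The left side of \eqref{sel} is continuous in $g$ and the right side is lower semicontinuous, so the same $y$ works near $g$. The condition is convex in $y$, and a partition of unity gives $x_k(\cdot)$.

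At the end we have $\sum_\iota g_\iota(H_\iota(x(g)))<C$ for every $g$. Consider the convex sets
\[
\Omega(g)=\Big\{g'\in\Omega:\sum_\iota g'_\iota(H_\iota(x(g)))>C\Big\}.
\]
For each $g'$ the set $\{g:g'\in\Omega(g)\}$ is open. If every $\Omega(g)$ were non-empty, Browder's fixed point theorem \cite[Theorem 1]{Br} would give $g\in\Omega(g)$, which is impossible. So some $\Omega(g)$ is empty, and $x(g)$ is as required.
\end{proof}

The next theorem produces almost central cone pairs whose support is reached, on average, by a random unitary using few bits.

\begin{theorem}\label{family}
There are universal constants $\ep,c,C>0$ and $R\in\mathbb N$ with the following property. Let $\A$ be separable and $\Z$-stable, let $d_{\rm cb}(\A,\B)<\ep$, and let $f\in\B_\omega$ be a positive contraction. Let $M=\Lambda^5$, where $\Lambda$ is a sufficiently large power of $2$, and let $\G$ be a set of at most $2^{M^2}$ contractions in $\tilde\B_\omega$. Then $\tilde\B_\omega$ contains cone pairs $(p_i,x_i)_{i\le R}$ and a random unitary $u$, using at most $CM$ bits, such that
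\begin{itemize}
\item[(a)] the $p_i$, the $x_i$ and all values of $u$ commute with $\G\cup\{f\}$ within $M^{-90}$;
\item[(b)] $S=\sum_i(x_i^*x_i+x_ix_i^*)$ satisfies $S\le1$ and $\Ex S^u\ge c-C(1-f^2)$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $m=M^{200}$ and adjoin $f$ to $\G$. The symbols $O$ and $o$ refer to $M\to\infty$ and are uniform in all other data. In the unital case the reader may think of $f=1$.

\emph{Step 1: the sites.} Since $\Z$ is simple, unital and non-commutative, it contains self-adjoint contractions $h_i$ and unitaries $v_i$, $i\le i_0$, with
\begin{equation}\label{c0}
\sum_i(v_i^*h_iv_i-h_i)^2\ge c_0>0.
\end{equation}
Here and below we repeat entries to make the sizes of index sets powers of $2$.

Write $\A=\A_0\otimes\Z$, and let $\hat\A=\A+1\otimes\Z$ in the multiplier algebra of $\A$, acting on $\Hs$. Every separable subset of $\hat\A_\omega$ commutes with a unital copy of $\Z$ in $\hat\A_\omega$. For a separable unital $\N\subset\tilde\B_\omega$ containing $f$, choose a separable $\mathcal S(\N)\subset\A_\omega$ such that every contractive column over $\N\cap\B_\omega$ is within $\ep$ of a column over $\mathcal S(\N)$. Let $h\in\hat\A_\omega\cap\mathcal S(\N)'$ be a self-adjoint contraction, and let $f'$ be a local unit for $\N\cap\B_\omega$. There is a self-adjoint contraction $z\in\B_\omega$ within $3\ep$ of $f'hf'$, which we call a \emph{lift of $h$ over $\N$}. Represent $\B(\Hs)_\omega$ faithfully and let $P$ be the support projection of $f$. Then
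\begin{equation}\label{lifts}
\delta(z,\N)\le10\ep,\quad\|(1-P)hP\|\le2\ep,\quad\|(z-h)P\|\le5\ep,\quad\|(1-1_{\hat\A})P\|\le\ep.
\end{equation}

Let $\E_0=\mathrm C^*(1,\G)$. Given $\E_{J-1}=:\E_{J,0}$, do the following for $k=1,\dots,m$. Choose a unital copy of $\Z$ in $\hat\A_\omega$ commuting with $\mathcal S(\E_{J,k-1})$ and with all copies of $\Z$ and all algebras $\mathcal S(\cdot)$ chosen earlier. Let $h_{J,k,i}$ and $v_{J,k,i}$ be the images of $h_i$ and $v_i$ in it. Lift the $h_{J,k,i}$ over $\E_{J,k-1}$, and adjoin the lifts $z_{J,k,i}$ to obtain $\E_{J,k}$. Finally put $v_{J,i}=\prod_kv_{J,k,i}$. Let $z'_{J,i,1}$ and $z'_{J,i,2}$ be lifts of its real and imaginary parts over $\E_{J-1}$, and adjoin them to $\E_{J,m}$ to obtain $\E_J$.

This is the setting of Theorem \ref{lift}, with $10\ep$ in place of $\ep$ and with $3i_0$ classes. The inclusions $\N_k\subset\M_k$ are $\E_{J,k-1}\subset\E_{J,k}$ for unprimed sites and $\E_{J-1}\subset\E_J$ for primed ones. We shall use $M^{O(1)}$ cells.

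\emph{Step 2: words.} For $w\in\mathbb R^\Sigma$ put $X(w)=\sum w_kx_k$ and $e(w)=\exp(iX(w))$, where the $x_k$ are about to be chosen. A \emph{word} is a finite sequence $(w_1,\dots,w_l)$ of such vectors, its \emph{letters}; its value is $e(w_1)\cdots e(w_l)$. Words are added letter by letter, after padding with zeros.

The words in Steps 3, 4 and 6 have length $O(1)$, their letters satisfy $\|w\|_\infty\le m^{-1/2}$, and they are defined without reference to the $x_k$. Let $\W$ consist of all their letters and the restrictions of these to intervals of cells. The counts of bits below give $|\W|=2^{O(M)}$. Write $w\prec w'$ if all cells supporting $w$ precede all cells supporting $w'$.

Apply Theorem \ref{lift} to the sets $\{k:\pm w'_k>t\}$, for $w'\in\W$ and $t\ge0$. Pair each of them with the following elements $b$: those of $\G$; the $x_k/2$ from cells preceding $w'$; and the $e(sw)$ with $w\in\W$, $w\prec w'$ and $s$ in a grid of mesh $|\Sigma|^{-2}$ in $[0,1]$. There are $2^{O(M^2)}$ pairs. Integrating over $t$, we obtain $x_k$ within $100\ep$ of the lifts such that
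\begin{equation}\label{comm}
\|[X(w'),b]\|=O(M^2\|w'\|_\infty)
\end{equation}
for all these $b$, and hence for $b=e(sw)$ with any $s\in[0,1]$. The same bound holds for $[e(w'),b]$. It also holds for $e(w+w')-e(w)e(w')$, as one sees by differentiating $e(-s(w+w'))e(sw)e(sw')$. In particular, with $\eta=M^{-98}$:
\begin{itemize}
\item[$(*)$] The values of our words commute with $\G$ within $O(\eta)$. The values of $n$ words supported on disjoint intervals commute within $O(\eta)$, and their product is within $O(n^2\eta)$ of the value of their sum.
\end{itemize}

\emph{Step 3: a first family of commutators.} A \emph{block of order $l$} is an interval of $mM^l$ cells. Let $\sigma,\tau\in\{\pm1\}^m$ be independent random sign vectors, each $6$-wise independent and using $O(\log M)$ bits. Choose $i\le i_0$ and $\theta\in\{1,2\}$ uniformly and independently. On a block of order $0$, with its cells numbered $J=1,\dots,m$, define vectors $a,b$ by
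\[
X(a)=\frac\kappa{\sqrt m}\sum_{J,k}\sigma_kx_{J,k,i},\qquad X(b)=\frac{\kappa'}{\sqrt m}\sum_J\tau_Jx'_{J,i,\theta},
\]
where $\kappa,\kappa'\in(0,1)$. Put $y=c(e(a),e(b))$ and $\alpha=\mathrm{Ad}\,e(a)$. We claim that for suitable universal $\kappa,\kappa',\ep,c_1>0$,
\begin{equation}\label{base}
\Ex|\alpha(y)-y|^2\ge c_1f^2-O(\eta).
\end{equation}

We use Taylor's formula in the norm $\|\Ex|\cdot|^2\|^{1/2}$. Consider a product of fixed bounded operators and exponentials $\exp(itm^{-1/2}\sum\sigma_kd_k)$, with bounded self-adjoint $d_k$. Expand it from the right to total order $p-1$, where $p\le3$. Each remainder is a bounded operator times a monomial of degree $p$ in the sums. Counting pairings of indices shows that such a monomial has norm $O(t^p)$, uniformly in $m$.

Let $\xi=P\xi$ be a unit vector. Expanding in $\tau$ gives $\alpha(y)-y=i(\alpha-1)^2(X(b))+O(\kappa'^2)$, so
\begin{equation}\label{first}
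\big(\Ex\|(\alpha(y)-y)\xi\|^2\big)^{1/2}\ge\kappa'\Big(\avg_J\Ex\|(\alpha-1)^2(x'_{J,i,\theta})\xi\|^2\Big)^{1/2}-O(\kappa'^2).
\end{equation}
Fix $J$ and $i$, and put $\tilde v=x'_{J,i,1}+\sqrt{-1}\,x'_{J,i,2}$. Split $a=a_<+a_J+a_>$ according to the position of the cells relative to $J$. The unitary $e(a_<)\in\E_{J-1}$ commutes with $\tilde v$ within $O(\ep)$ by \eqref{lifts}, and $e(a_>)$ does so within $O(\eta)$ by \eqref{comm}. By $(*)$ we may therefore replace $a$ by $a_J$ in $(\alpha-1)^2(\tilde v)$, at the cost $O(\ep+\eta)$. Expanding in $\sigma$ now gives
\[
\Ex_\sigma(\alpha-1)^2(\tilde v)=-\kappa^2\avg_k\,[x_{J,k,i},[x_{J,k,i},\tilde v]]+O(\kappa^3+\ep+\eta).
\]
When this is applied to $\xi$, \eqref{lifts} lets us replace $x_{J,k,i}$ by $h=h_{J,k,i}$ and $\tilde v$ by $v=v_{J,i}$. Since $\mathrm{Re}\,v^*[h,[h,v]]=(v^*hv-h)^2$, \eqref{c0} yields
\[
\sum_i\|\Ex_\sigma(\alpha-1)^2(\tilde v)\xi\|\ge c_0\kappa^2-O(\kappa^3+\ep+\eta).
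\]
The implied constants depend only on $i_0$, apart from those multiplying $\eta$. Choose $\kappa$ small, and then $\ep$ and $\kappa'$ small. Then the right side of \eqref{first} is bounded below by some $c_1^{1/2}>0$. Thus $f(\Ex|\alpha(y)-y|^2)f\ge c_1f^2$, and \eqref{base} follows because $\alpha(y)-y$ commutes with $f$ within $O(\eta)$. This fixes $\ep$.

A block $I$ of order $1$ consists of $M$ blocks of order $0$. Give them pairwise independent copies of $(\sigma,\tau,i,\theta)$. This uses $s=O(\log M)$ bits, which we regard as a \emph{label} $\lambda$ in the group $\mathcal L=(\mathbb Z/2)^s$. Put $F=|\mathcal L|$, so $m\le F\le M^{O(1)}$. Let $a_{I,\lambda}$ and $b_{I,\lambda}$ be the sums of the vectors $a$ and $b$ of the sub-blocks. Let $u_{I,\lambda}$ be the random one-letter word whose restriction to each sub-block is $0$ or $-a$, according to a fair coin. Identifying words with their values, put
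\[
y_{I,\lambda}=c\big(e(a_{I,\lambda}),e(b_{I,\lambda})\big),\qquad V_{I,\lambda}=\var_{u_{I,\lambda}}(y_{I,\lambda}).
\]
Apply Lemma \ref{moment}(ii) to the pairs $(y,\alpha(y))$, with $\beta=c_1M/4$ and $w=f^2$. Together with $(*)$ it gives
\begin{equation}\label{dense}
\avg_\lambda V_{I,\lambda}\ge f^2-o(1).
\end{equation}

\emph{Step 4: shrinking the letters with the labels fixed.} We extend these definitions to blocks of order $l+1$, so that \eqref{dense} persists while $a_{I,\lambda}$ and $b_{I,\lambda}$ have sup norm at most $\Lambda^{-l}m^{-1/2}$.

Fix $\lambda$ and a block $I'$ of order $l$, with data $a,b,u$. Put $U=e(a/\Lambda)$, $V=e(b/\Lambda)$ and $y=c(U,V)$. For $0\le p<\Lambda$ and $0\le q\le\Lambda$ let
\[
t_{p,q}=U^pV^qc(U,V^{\Lambda-q})V^{-q}U^{-p}\,c(U^p,V^\Lambda).
\]
Then $t_{p,0}=c(U^{p+1},V^\Lambda)$, $t_{p,\Lambda}=c(U^p,V^\Lambda)$, and $t_{p,q}=U^pV^q\,y\,V^{-q}U^{-p}\,t_{p,q+1}$ for $q<\Lambda$. Hence
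\[
y_{I',\lambda}=y^{g_1}\cdots y^{g_{\Lambda^2}},
\]
where the $g_n$ and the tails $t_n=y^{g_{n+1}}\cdots y^{g_{\Lambda^2}}$ are values of words of length at most $12$.

Let $u'$ be an independent copy of $u$, choose $n\le\Lambda^2$ uniformly, and form the random words
\[
r=g_n\,u\,t_n^{u'},\qquad r'=g_n\,u'\,t_n^{u'}.
\]
By telescoping, $y_{I',\lambda}^u-y_{I',\lambda}^{u'}$ is the sum over $n$ of the elements $y^r-y^{r'}$, each multiplied on the left by a unitary. Therefore
\[
\tfrac14\Ex|y^r-y^{r'}|^2\ge\tfrac12\Lambda^{-4}V_{I',\lambda}.
\]

For $I$ of order $l+1$, with sub-blocks $I'$, put $a_{I,\lambda}=\sum a_{I',\lambda}/\Lambda$ and $b_{I,\lambda}=\sum b_{I',\lambda}/\Lambda$. Choose the pairs $(r,r')$ for the $M$ sub-blocks pairwise independently, select one member of each by a fair coin, and let $u_{I,\lambda}$ be the sum of the selected words. By $(*)$ and Lemma \ref{moment}(ii), with $\beta=\Lambda/2$,
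\[
V_{I,\lambda}\ge\avg_{I'}V_{I',\lambda}-o(1).
\]
We perform this step $\ell$ times, for a universal $\ell$ fixed in Step 5. The words then have length $O(1)$ and use $O(M)$ bits, and \eqref{dense} holds. The data of different blocks of the same order are translates of one another.

From now on, blocks have order $\ell+1$. By \eqref{comm}, $e(a_{I,\lambda})$ and $e(b_{I,\lambda})$ commute within $O(\Lambda^{-\ell})$ with $\G$ and with the corresponding unitaries, of any label, of all other blocks. The number $F$ does not depend on $\ell$.

\emph{Step 5: removing the labels.} Call an error \emph{negligible} if it is $O(M^{C'}\Lambda^{-\ell})$ with $C'$ independent of $\ell$. An \emph{array} consists of $3F$ disjoint blocks $I(\rho,j)$, where $\rho\in\{1,2,3\}$ and $j\in\mathcal L$. Apply Lemma \ref{cone}, with $\alpha=10^{-3}$, to $e(a_{I,\lambda})$ and $e(b_{I,\lambda})$ for $I=I(\rho,j)$. This gives cone pairs $(p^\rho_{j,\lambda,i},x^\rho_{j,\lambda,i})_{i\le R_0}$. Put $S^\rho_{j,\lambda}=\sum_i|x^\rho_{j,\lambda,i}|^2$.

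Fix $i_1,i_2,i_3\le R_0$, suppress the index $i_\rho$ in row $\rho$, and define
\[
H=\sum_{j,\lambda}p^1_{j,\lambda}\,x^2_{j+\lambda,\lambda},\qquad K=\sum_{j,\lambda}x^1_{j,\lambda}\,x^3_{j+\lambda,\lambda}.
\]
Up to a negligible error,
\[
[H,K]=\sum_{j,\lambda,\lambda'}[p^1_{j,\lambda},x^1_{j,\lambda'}]\,x^2_{j+\lambda,\lambda}\,x^3_{j+\lambda',\lambda'},
\]
and different terms involve different triples of blocks.

Fix $(j,\lambda)$ as well. Write $p^\rho,x^\rho,S^\rho$ for the elements with label $\lambda$ of the three blocks
\begin{equation}\label{blocks}
I(1,j),\qquad I(2,j+\lambda),\qquad I(3,j+\lambda).
\end{equation}
Let $\Delta=\prod_\rho(\mathrm{id}-\mathrm{Ad}\,e^{-i\pi p^\rho})$. This map annihilates, up to negligible errors, every term that misses one of these blocks. Hence $\Delta[H,K]=8x^1x^2x^3$ up to a negligible error. For the same reason $\Delta[H',K']=O(1)$ up to a negligible error, when $H'$ is the real or imaginary part of $H$ and $K'$ is that of $K$.

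Let $\pi$ denote one of the $4R_0^3$ choices of $(i_1,i_2,i_3,H',K')$. With $\mu=F^{-7}$ put
\[
y=c(e^{i\mu H'},e^{i\mu K'})=1-\mu^2[H',K']+O(\mu^3F^6),\qquad w_\pi=\mu^{-4}|\Delta y|^2.
\]
For large $\ell$ it follows that $0\le w_\pi\le C_2$ for a universal $C_2$, and that
\begin{equation}\label{w}
\sum_\pi w_\pi\ge S^1S^2S^3-o(1).
\end{equation}
Let $u$ be uniformly distributed on the eight subproducts of $\prod_\rho e^{i\pi p^\rho}$. Then $\Delta y$ is a signed sum of the eight elements $y^u-\Ex y^u$, so
\[
\var_u(y)\ge\beta_0\,w_\pi/C_2,\qquad\beta_0=C_2\mu^4/64.
\]

We amplify this bound. Take $M$ disjoint arrays, multiply their unitaries $e^{i\mu H'}$ together, and do the same with their unitaries $e^{i\mu K'}$. Up to a negligible error, the commutator of the two products is the product of the elements $y$. Apply Lemma \ref{moment}(ii) to pairwise independent pairs $(y^u,y^{u'})$. It gives a new random unitary for which the bound holds, up to a negligible error, with $w_\pi$ replaced by its average over the arrays and $\beta_0$ replaced by $\beta_1=M\beta_0/(4+M\beta_0)$.

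Repeat this $\ell'$ times. Since $\beta_{n+1}\ge\min(M\beta_n/8,1/2)$ and $\beta_0\ge M^{-O(1)}$, a universal $\ell'$ independent of $\ell$ gives $\beta_{\ell'}\ge1/2$. We obtain unitaries $U_\pi,V_\pi$, built from $M^{\ell'}$ arrays, which \emph{do not depend on $(j,\lambda)$}. For each $(j,\lambda)$, choose $\pi$ at random and take the corresponding random unitary; call the result $u'_{j,\lambda}$. It uses $O(M)$ bits. By \eqref{w}, the element $D=\sum_\pi|c(U_\pi,V_\pi)-1|^2$ satisfies
\begin{equation}\label{D}
\Ex D^{u'_{j,\lambda}}\ge c_2\avg_{\rm arrays}S^1S^2S^3-o(1)
\end{equation}
for a universal $c_2>0$. The commutators of $\G$ with $U_\pi$, $V_\pi$ and $u'_{j,\lambda}$ are negligible. Only boundedly many exponents $C'$ have occurred, and we now fix $\ell$ so that all negligible errors are $O(\eta)$.

\emph{Step 6: conclusion.} For each $(j,\lambda)$ place three independent copies of the random word of Step 4, with label $\lambda$, on the blocks \eqref{blocks}. Use the same three samples in every array, and let $u''_{j,\lambda}$ be the sum of all these words. This is a single word of length $O(1)$ using $O(M)$ bits, so $(*)$ applies to it.

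Consider one array, and let $V^\rho$ be the element $V_{I,\lambda}$ of the $\rho$-th block in \eqref{blocks}. By operator monotonicity,
\[
S^\rho\ge\tilde S^\rho:=S^\rho(1+S^\rho)^{-1}\ge\tfrac15|y_{I,\lambda}-1|^2-10^{-3}.
\]
So $Q^\rho=\Ex(\tilde S^\rho)^{u_{I,\lambda}}$ is a positive contraction with $Q^\rho+10^{-3}\ge V^\rho/5$. Cut $u''_{j,\lambda}$ into the three blocks and the at most four intervals complementary to them. Then $(*)$ gives, up to $o(1)$,
\[
\Ex(S^1S^2S^3)^{u''_{j,\lambda}}\ge Q^1Q^2Q^3\ge\frac{V^1V^2V^3}{125}-\frac4{1000}\ge\frac{V^1+V^2+V^3-2}{125}-\frac4{1000}.
\]
Now choose $(j,\lambda)$ uniformly. Then $(j+\lambda,\lambda)$ is uniform too, so by \eqref{dense} each $V^\rho$ has mean at least $f^2-o(1)$. With \eqref{D}, the random unitary $u=u'_{j,\lambda}u''_{j,\lambda}$ satisfies
\[
\Ex D^u\ge c_2\Big(\frac4{1000}-\frac3{125}(1-f^2)\Big)-o(1).
\]
Apply Lemma \ref{cone} to each pair $U_\pi,V_\pi$, with $\alpha=c_2/(4000R_0^3)$, and rescale the resulting $x_i$ so that $S\le1$. This gives (b). All commutators in (a) are $O(\eta)$.
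\end{proof}

We now move the coordinate of the column formed by the values of $u$ into the algebra.

\begin{theorem}\label{nochar}
Let $\A$ be separable and $\Z$-stable, let $\B$ be separable, and suppose that $d_{\rm cb}(\A,\B)<\ep$, with $\ep$ as in Theorem \ref{family}. Then $F_{\omega'}(\B)$ has no characters for some free ultrafilter $\omega'$.
\end{theorem}

\begin{proof}
Let $f$ be a local unit for $\B$, and let $M$ be as in Theorem \ref{family}. Let $L=O(M)$ be the number of bits there, and put $k=M^2$ and $N=2L+1$; we may assume $k\le2^L$. Apply that theorem $Nk$ times in succession. Each time, $\G$ consists of the first $M$ terms of a fixed dense sequence in the unit ball of $\B$, all elements produced earlier, and their adjoints. There are $2^{O(M)}$ of these.

We obtain copies indexed by $\nu=(j,l)$, where $j\le N$ and $l\le k$, with data $(p_{\nu,i},x_{\nu,i})$, $S_\nu$ and $u_\nu$. Different copies commute within $M^{-90}$, and there are only $O(M^3)$ of them. So all errors below that come from commuting elements of different copies are $O(M^{-10})$, even after taking square roots of commutator norms.

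Put $K_j=\sum_lS_{j,l}$ and $K=\sum_jK_j$. Choose smooth functions $\phi_0,\phi_1\colon[0,\infty)\to[0,1]$ with $\phi_0(0)=1$, $\phi_0=0$ on $[1,\infty)$, $\phi_1=0$ on $[0,1]$ and $\phi_1=1$ on $[2,\infty)$. Put $d_j=\phi_0(K_j)$ and $e_j=\phi_1(K_j)$, so that $d_je_j=0$.

For $s\in\{0,1\}^{2L}$ let $u_{j,s}$ be the product over $l$ of pairwise independent samples of the $u_{j,l}$, with seed $s$. Since $1-e_j^2\le3(1+K_j)^{-1}$, Lemma \ref{moment}(i) gives
\[
\avg_s(1-e_j^2)^{u_{j,s}}\le6(2+T_j)^{-1}+O(M^{-10}),\qquad T_j=\sum_l\Ex S_{j,l}^{u_{j,l}}.
\]
Here $T_j\ge k(c-C(1-f^2))$ and $\|[T_j,f]\|=O(kM^{-90})$. For a contraction $b\in\B$ put $Y=(2+T_j)^{-1}b$. As $fb=b$, we have $\|(1-f^2)Y\|=O(kM^{-90})$, and so
\[
\|Y\|\ge\|Y^*(2+T_j)Y\|\ge kc\|Y\|^2-O(k^2M^{-90}).
\]
Thus $\|Y\|=O(1/k)$, and
\begin{equation}\label{fail}
b^*\Big(\sum_j\avg_s(1-e_j^2)^{u_{j,s}}\Big)b=O(N/k)=o(1).
\end{equation}

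For $J\subset\{1,\dots,N\}$ let $Q_J$ be the ordered product whose $j$-th factor is $e_j$ if $j\in J$ and $d_j$ otherwise. Put $d=Q_\emptyset$. Choose distinct non-empty sets $J(s)$, and define
\[
W=2^{-L}\sum_sQ_{J(s)}\,u_s,\qquad u_s=\prod_{j\in J(s)}u_{j,s}.
\]
The row $Q=(Q_J)_J$ is the product of amplifications of the $N$ contractive rows $(d_j\ \ e_j)$. It is therefore contractive, and its commutator with any element is bounded by the sum of those of the $N$ factors. Each factor has a diagonal Gram matrix, so $Q^*Q=\mathrm{diag}(|Q_J|^2)+o(1)$.

Now $W$ is the product of $Q$ with the isometric column whose non-zero entries are the $2^{-L}u_s$. Hence $W$ is a contraction, and $\|[W,b]\|\to0$ for every $b\in\B$; the number of terms in the sum does not enter these estimates. Moreover $d^*W=o(1)$ and, up to $o(1)$,
\begin{equation}\label{WW}
W^*W=\avg_s\prod_{j\in J(s)}(e_j^2)^{u_{j,s}}\prod_{j\notin J(s)}d_j^2\ \ge\ d^*d-\sum_j\avg_s(1-e_j^2)^{u_{j,s}}.
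\end{equation}

Next order the indices $\nu$ and form the Jordan--Wigner sums
\[
\Gamma_i=\sum_\nu\Big(\prod_{\nu'<\nu}e^{\sqrt{-1}\,\pi p_{\nu',i}}\Big)x_{\nu,i}\qquad(i\le R).
\]
If different copies commuted exactly, each summand would have square zero and would anticommute with the other summands and their adjoints. Therefore
\[
\Gamma_i^2=o(1),\qquad\sum_i(\Gamma_i^*\Gamma_i+\Gamma_i\Gamma_i^*)=K+o(1).
\]
Put $G=(1+K)^{-1/2}$. For $\Gamma$ equal to one of the $\Gamma_i$ or $\Gamma_i^*$, write
\begin{equation}\label{factor}
\Gamma G=\Gamma(1+\Gamma^*\Gamma)^{-1/2}\cdot(1+\Gamma^*\Gamma)^{1/2}G.
\end{equation}
Both factors are bounded as $M\to\infty$ and asymptotically commute with $\B$, as do $G$ and $d$. The square of the first factor is $(1+\Gamma\Gamma^*)^{-1/2}\Gamma^2(1+\Gamma^*\Gamma)^{-1/2}=o(1)$.

Let $M\to\infty$ along a free ultrafilter. An ultrapower of $\B_\omega$ is an ultrapower $\B_{\omega'}$, so these finitely many bounded sequences define elements of $F_{\omega'}(\B)$. There $d^*W=0$, and $W^*W\ge d^*d$ by \eqref{fail} and \eqref{WW}.

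Suppose that $\chi$ is a character of $F_{\omega'}(\B)$. By \eqref{factor} it vanishes on each $\Gamma G$. Since $1-G^2=\sum_\Gamma|\Gamma G|^2$, we get $\chi(G)=1$. For a constant $C'$ we have $1-d_j^2\le C'K_j$, and hence $G(1-d^*d)G\le C'(1-G^2)$. So $\chi(d^*d)=1$. Then $d^*W=0$ forces $\chi(W)=0$, which contradicts $W^*W\ge d^*d$.
\end{proof}

\begin{corollary}\label{main}
There is a universal $\gamma>0$ such that, whenever $\A,\B\subset\B(\Hs)$ are $\mathrm C^*$-algebras with $d(\A,\B)<\gamma$ and $\A$ is separable and $\Z$-stable, $\B$ is $\Z$-stable.
\end{corollary}

\begin{proof}
For $\gamma<1/2$ the algebra $\B$ is separable \cite[Section 2]{CSSWW}. For small $\gamma$, Theorem \ref{cb} gives $d_{\rm cb}(\A,\B)<\ep$. Now apply Theorem \ref{nochar}, followed by Theorem \ref{crit} and the remark after it.
\end{proof}

Since $\gamma$ does not depend on $\A$, we also obtain:

\begin{corollary}
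The $\Z$-stable algebras form an open and closed subset of the space of separable $\mathrm C^*$-subalgebras of $\B(\Hs)$.
\end{corollary}

\end{document}
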